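# Abelian values of algebraic functions at singular moduli

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper proves a converse to the main theorem of complex multiplication. It comes from a Hilbert irreducibility theorem in which the variable is specialised only to singular moduli.

Let $j:\mathbb H\to\mathbb C$ be the modular invariant. For a singular modulus $\sigma=j(\tau)$ put $k_\sigma=\mathbb Q(\tau)$. Let $\mathcal F$ be the field of modular functions for congruence subgroups with algebraic Fourier coefficients. For each element of $\mathcal F$ there is a number field $K$ such that its finite values at quadratic points $\tau$ lie in $Kk_\sigma^{\rm ab}$. The converse problem asks whether any other algebraic function of $j$, such as a modular function for a noncongruence subgroup, can take abelian values infinitely often.

**1.1. Definition.** Let $K$ be a number field and $0\ne P\in K[J,T]$. A singular modulus $\sigma$ is *abelian for $P$* if $P(\sigma,T)$ has a root in $(Kk_\sigma)^{\rm ab}$.

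**1.2. Theorem.** *If infinitely many singular moduli are abelian for $P$, then $P(j,T)$ has a root in $\mathcal F$.*

**1.3. Theorem.** *If $P(j,T)$ is irreducible over $\mathcal F$, then $P(\sigma,T)$ is irreducible over $(Kk_\sigma)^{\rm ab}$ for all but finitely many singular moduli $\sigma$.*

Both the CM field and the conductor vary freely. The theorems are unconditional but ineffective.

The corresponding result for roots of unity is the cyclotomic irreducibility theorem of Dvornicich and Zannier [5]; see Zannier [19] for algebraic groups. On the modular side, the closest results we know are those of Cornut [2] and Vatsal [17] on Heegner points, in which the CM field is fixed and the conductor runs over powers of a prime. Ihara [9] showed that splitting at all supersingular points characterises congruence covers in characteristic $p$. We know of no earlier result covering all singular moduli. Here are two consequences.

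**1.4. Corollary.** *Let $a\in K$ and $n\ge2$, with $(a,n)\ne(0,3),(1728,2)$. Then $\sigma-a$ is an $n$-th power in $(Kk_\sigma)^{\rm ab}$ for only finitely many $\sigma$.*

**1.5. Corollary.** *Let $\phi:X_0(N)\to A$ be a modular parametrisation of an elliptic curve over $\mathbb Q$. Let $p$ be a prime not dividing $\deg\phi\cdot|{\rm SL}_2(\mathbb Z/N)|$. Then $\phi(x)\notin pA(k^{\rm ab})$ for all but finitely many CM points $x$, where $k$ is the CM field of $x$.*

The proof depends on how certain small primes decompose in the CM field. Split primes make Galois conjugates into Hecke translates, as in Edixhoven [6]. The translates of a non-modular function are independent over $\mathcal F$ (§3), so they supply very many monomials of small degree. An auxiliary function and a Frobenius congruence, in the manner of Dobrowolski [3], then give a contradiction (§5). At a non-split prime we use supersingular reduction, as Cornut and Vatsal do. The local obstruction needed there is itself produced by the split case (§6).

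The setting is described in §2, and the arithmetic inputs are collected in §4. The proofs are completed in §7, and §8 states two further problems.

## 2. The modular setting

Fix $N\ge3$ and a number field $K$, Galois over $\mathbb Q$, containing $\zeta_N$. Let $X=X_N$ be the affine curve over $K$ classifying pairs $(E,\alpha)$, where $\alpha$ is a basis of $E[N]$ with Weil pairing $\zeta_N$. It has a smooth model over $\mathcal O_K[1/N]$. A prime that splits completely in $K$ is $\equiv1\bmod N$.

For a CM point $x\in X$ we write $k$ for its CM field, $D$ for the discriminant of ${\rm End}(E)$, and $f$ for the conductor.

**2.1. Definition.** A *cover* of a modular curve $Z$ is a finite map $Y\to Z$ from a normal, geometrically irreducible curve. Ramification is allowed. A Galois cover *has no congruence part* if $\overline{\mathbb Q}(Y)$ and $\mathcal F$ are linearly disjoint over $\overline{\mathbb Q}(Z)$.

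**2.2. Theorem.** *Let $\pi:Y\to X$ be a Galois cover with no congruence part, defined over $K$ together with its group $G$. For all but finitely many CM points $x$, the group ${\rm Gal}(\overline{\mathbb Q}/(Kk)^{\rm ab})$ is transitive on $\pi^{-1}(x)$.*

**2.3. Deduction of Theorems 1.2 and 1.3.** We may assume that $P$ has no repeated factor. Let $L$ be the splitting field of $P(j,T)$ over $\overline{\mathbb Q}(j)$, and choose $N$ with $L\cap\mathcal F\subset\overline{\mathbb Q}(X_N)$. Then $L\,\overline{\mathbb Q}(X_N)$ defines a Galois cover $Y\to X_N$ with no congruence part and with group $G={\rm Gal}(L\mathcal F/\mathcal F)$.

Enlarging $K$ only enlarges $(Kk)^{\rm ab}$. So we may assume that $Y$, $G$ and the roots of $P(j,T)$, viewed as functions on $Y$, are defined over $K$.

For all but finitely many $\sigma$, the values of these functions at a point of $Y$ above $\sigma$ are distinct and are the roots of $P(\sigma,T)$. By 2.2, functions in the same $G$-orbit take values conjugate over $(Kk_\sigma)^{\rm ab}$. The $G$-orbits correspond to the irreducible factors of $P(j,T)$ over $\mathcal F$, and both theorems follow. ∎

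Suppose that all prime factors of $m$ are $\equiv1\bmod N$. Let $Z(m)$ classify triples $(E,\alpha,C)$ with $C$ cyclic of order $m$. For $d\mid m$ define
$$p_d:Z(m)\to X,\qquad (E,\alpha,C)\mapsto(E/C[d],\alpha).$$
Analytically, $Z(m)=(\Gamma(N)\cap\Gamma_0(m))\backslash\mathbb H$ and $p_d$ is $z\mapsto dz$. Each $p_d$ has degree $m\prod_{q\mid m}(1+1/q)$.

For a cover $Y\to X$, let $W(Y,m)$ be the fibre product over $Z(m)$ of the curves $p_d^*Y$, $d\mid m$. We pass freely to its normalisation.

**2.4. Theorem.** *If $Y\to X$ is Galois with group $G$ and has no congruence part, then $W(Y,m)$ is geometrically irreducible. It is a Galois cover of $Z(m)$ with group $\prod_{d\mid m}G$ and with no congruence part.*

## 3. Proof of Theorem 2.4

In this section we extend scalars to $\mathbb C$. The group ${\rm GL}_2^+(\mathbb Q)$ acts on $\mathcal F$, and hence on the set of finite Galois extensions of $\mathcal F$ in an algebraic closure.

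The first lemma is a variant of an argument of Serre, as extended by Calegari, Dimitrov and Tang [1, §4]. The invariance argument in its last step follows theirs.

**3.1. Lemma.** *No Galois extension $L'/\mathcal F$ with finite simple group $Q$ is stable under a congruence subgroup $\Lambda$ of ${\rm SL}_2(\mathbb Z[1/\ell])$.*

**Proof.** Suppose that $L'$ is stable. Its branch points in $\mathbb H$ form a closed discrete $\Lambda$-invariant set. Since $\Lambda$ is dense in ${\rm SL}_2(\mathbb R)$, this set is empty. So $L'$ consists of modular functions for finite index subgroups of ${\rm SL}_2(\mathbb Z)$.

Let $\widehat S$ be the completion of ${\rm SL}_2(\mathbb Q)$ with respect to those subgroups. There is an exact sequence
$$1\to\mathcal C\to\widehat S\to{\rm SL}_2(\mathbb A_f)\to1,$$
and $L'$ corresponds to a quotient $Q$ of $\mathcal C$ whose kernel is normalised by $\Lambda$. Let $\mathcal E$ be the preimage of ${\rm SL}_2(\mathbb Q_\ell)$. By strong approximation, the closure $\widehat{\Lambda'}$ of any congruence subgroup $\Lambda'\subset{\rm SL}_2(\mathbb Z[1/\ell])$ contains $\mathcal E$, and $\widehat{\Lambda'}/\mathcal E$ is profinite.

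Every finite index subgroup of ${\rm SL}_2(\mathbb Z[1/\ell])$ is a congruence subgroup [11, 15]. Hence:

$(*)$ Every continuous homomorphism from $\widehat{\Lambda'}$ to a finite group kills $\mathcal C$.

Apply $(*)$ to the conjugation action $\widehat\Lambda\to{\rm Aut}(Q)$. It shows that $Q$ is abelian, say $Q=\mathbb Z/q$. Since ${\rm SL}_2(\mathbb Q_\ell)$ has no non-trivial finite quotient, $\mathcal E$ acts trivially on $Q$. Thus
$$V={\rm Hom}_{\rm cont}(\mathcal C,\mathbb Z/q)^{\mathcal E}\ne0.$$

Each $\chi\in V$ defines a topological central extension of ${\rm SL}_2(\mathbb Q_\ell)$, with class $c(\chi)\in H^2({\rm SL}_2(\mathbb Q_\ell),\mathbb Z/q)$. The map $c$ is linear. It is $\widehat S$-invariant, because $\widehat S$ acts on ${\rm SL}_2(\mathbb Q_\ell)$ by inner automorphisms.

We claim that $c$ is injective. If $c(\chi)=0$, then $\chi$ extends uniquely to a continuous homomorphism $\tilde\chi:\mathcal E\to\mathbb Z/q$. The stabiliser of $\chi$ in $\widehat S$ is open and contains $\mathcal E$, so it contains some $\widehat{\Lambda'}$. This group normalises $\ker\tilde\chi$, and $\widehat{\Lambda'}/\ker\tilde\chi$ is profinite. So $(*)$ gives $\chi=0$.

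It follows that $\widehat S$ fixes $V$ pointwise. A non-zero $\chi\in V$ therefore defines a central extension of ${\rm SL}_2(\mathbb A_f)$ that splits over ${\rm SL}_2(\mathbb Q)$. By Moore's theorem, the restriction
$$H^2({\rm SL}_2(\mathbb A_f),\mathbb R/\mathbb Z)\to H^2({\rm SL}_2(\mathbb Q),\mathbb R/\mathbb Z)$$
is injective [12, 14]. So $\chi$ extends to a continuous character of $\widehat S$. This character is trivial on the dense perfect subgroup ${\rm SL}_2(\mathbb Q)$, a contradiction. ∎

The next lemma separates translates at an extremal vertex of a tree. Pila and Tsimerman [13, §4] use such vertices to separate translates of $j$.

**3.2. Lemma.** *Let $\Gamma=\Gamma(N)\cap\Gamma_0(m)$, and let $\ell\equiv1\bmod N$ be a prime not dividing $m$. Let $Y$ be a Galois cover of $\Gamma\backslash\mathbb H$ with no congruence part, and put $L=\mathcal F\,\mathbb C(Y)$. Then the translates $L_0,\dots,L_M$ of $L$ under $z\mapsto\ell^iz$ are linearly disjoint over $\mathcal F$.*

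**Proof.** Let $\Lambda^+\subset{\rm GL}_2(\mathbb Z[1/\ell])$ consist of the matrices that have determinant a power of $\ell$, are $\equiv1\bmod N$, and are upper triangular mod $m$. Put $\Lambda=\Lambda^+\cap{\rm SL}_2$.

The group $\Lambda$ is dense in ${\rm SL}_2(\mathbb Q_\ell)$, and ${\rm diag}(\ell,1)\in\Lambda^+$. So $\Lambda^+$ is transitive on oriented geodesic segments of any given length in the tree of ${\rm PGL}_2(\mathbb Q_\ell)$. The stabiliser of the base vertex $v_0$ is $\ell^{\mathbb Z}\Gamma$.

Put $G={\rm Gal}(L/\mathcal F)$. The Galois group of $L$ over the function field of $\Gamma\backslash\mathbb H$ is a direct product with $G$ as one factor. So $\Gamma$ acts on $G$ by inner automorphisms. Each Galois subextension $L'$ of $L/\mathcal F$ therefore has a well-defined translate $L'_v$ at each vertex $v$. We have $L_i=L_{v_i}$ for a geodesic $v_0,v_1,\dots$.

Suppose that $M$ is minimal with $L_M\cap L_0\cdots L_{M-1}\ne\mathcal F$. The intersection contains $L'_{v_M}$ for some $L'$ with simple Galois group. Choose $\gamma\in\Lambda$ fixing $v_0,\dots,v_{M-1}$ and moving $v_M$. It acts by an inner automorphism on
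$${\rm Gal}(L_0\cdots L_{M-1}/\mathcal F)=G^M,$$
so it preserves every Galois subextension. Hence $L'_{v_M}=L'_{\gamma v_M}$.

These two vertices are at distance two. By transitivity, $L'_v=L'_w$ whenever $v$ and $w$ are at even distance. So $L'$ is $\Lambda$-stable, contradicting 3.1. ∎

Theorem 2.4 follows by applying 3.2 successively to the primes dividing $m$. ∎

## 4. Arithmetic ingredients

The absolute logarithmic Weil height is denoted $h$. Implied constants may depend on $K$, $N$ and the cover under consideration, but not on the CM point.

### Complex multiplication

We use the following facts from [10, 16]. A CM point $x$ is defined over $Kk^{\rm ab}$. The Artin symbol of a finite idele $\xi$ of $k$ acts by
$$[\xi]:(\mathbb C/\mathfrak a,\alpha)\mapsto(\mathbb C/\xi^{-1}\mathfrak a,\ \xi^{-1}\alpha).\tag{4.1}$$

Suppose that $\ell\nmid D$ splits completely in $Kk$. Let $\mathfrak l$ be a prime of $Kk$ above $\ell$, and put $\mathfrak p=\mathfrak l\cap{\rm End}(E)$. Then $Kk(x)/Kk$ is unramified at $\mathfrak l$, and its Frobenius acts by
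$$(E,\alpha)\mapsto(E/E[\mathfrak p],\alpha).\tag{4.2}$$
By Deuring's theory, distinct singular moduli of discriminant $D$ remain distinct modulo every place above such an $\ell$.

If $k\not\subset K$, then $Kk\cap k^{\rm ab}=k(K\cap\mathbb Q^{\rm ab})$. So $[\xi]$ is induced by an element of ${\rm Gal}(\overline{\mathbb Q}/Kk)$ exactly when the Artin symbol of $N_{k/\mathbb Q}\xi$ is trivial on $K\cap\mathbb Q^{\rm ab}$.

### Degrees and heights

By Siegel's class number bound and by [8, Lemma 4.3], for every $\eta>0$,
$$[Kk(j(x)):Kk]\gg|D|^{1/3},\qquad h(j(x))\ll_\eta|D|^\eta.\tag{4.3}$$

### A lift of Frobenius

We need an explicit form of the overconvergence of the Deligne–Tate lift of Frobenius.

Let $R\in\mathcal O_K[J,T]$ be monic in $T$, with discriminant $\delta(J)\ne0$. Fix an embedding $K\subset\mathbb Q_\ell$ for which $\delta\not\equiv0\bmod\ell$. Put
$$\Delta(J)=\delta(J)(J^{\ell^2}-J),$$
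$$\mathcal V=\{(j,t,u)\in\overline{\mathbb Z}_\ell^{\,3}:R(j,t)=0,\ u\Delta(j)=1\}.$$
Let $\Phi_\ell$ be the modular polynomial, and let $z^\ell$ denote the coordinatewise power.

**4.1. Lemma.** *There is a series $\Psi=\sum_{\nu\ge0}\ell^\nu\Psi_\nu$, with $\Psi_\nu\in\mathbb Z_\ell[J,T,U]^3$ and $\deg\Psi_\nu\le c_\ell(\nu+1)$, where $c_\ell=\ell^{O(1)}$, having the following property. If $z=(j,t,u)$ and $z'=(j',t',u')$ lie in $\mathcal V$, and*
$$\Phi_\ell(j,j')=0,\qquad z'\equiv z^\ell\bmod\ell,$$
*then $z'=\Psi(z)$. The $a$-th iterate of $\Psi$ satisfies the same degree bound with $c_\ell^a$ in place of $c_\ell$.*

**Proof.** Write $z'=z^\ell+\varepsilon$, and expand the three equations
$$\Phi_\ell(j,j')=0,\qquad R(j',t')=0,\qquad u'\Delta(j')=1$$
in powers of $\varepsilon$. By Kronecker's congruence $\Phi_\ell\equiv(J^\ell-J')(J-J'^\ell)$ and the equations of $\mathcal V$, the constant terms are $\ell$ times polynomials in $z$.

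The linear part is triangular. Modulo $\ell$, its diagonal entries are
$$j^{\ell^2}-j,\qquad (\partial_TR)(j,t)^\ell,\qquad \Delta(j)^\ell.$$
Since $\delta$ lies in the ideal $(R,\partial_TR)$, each of these is inverted on $\mathcal V$ by a polynomial of degree $O(\ell^3)$. So the system implies an equation
$$\varepsilon=\ell A(z,\varepsilon)+B(z,\varepsilon).$$
Here $A$ and $B$ are polynomial maps over $\mathbb Z_\ell$, of degree at most $d=\ell^{O(1)}$ in $z$, and every term of $B$ has degree at least two in $\varepsilon$.

The right side is a contraction of $(\ell\overline{\mathbb Z}_\ell)^3$, so $\varepsilon$ is the limit of its iterates starting from $0$. It also preserves the closed set of series $\sum_{\nu\ge1}\ell^\nu P_\nu(z)$ with $\deg P_\nu\le d(2\nu-1)$. This gives $\Psi$.

Substituting $\Psi$ into a monomial of degree $e$ gives a series whose $\ell^\nu$-term has degree at most $c_\ell(\nu+e)$. The last assertion follows by induction. ∎

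### Supersingular reduction

Let $p$ split completely in $K$, and let $v$ be a place of $\overline{\mathbb Q}$ above $p$. Every supersingular point of $X$ modulo $v$ is rational over $\mathbb F_{p^2}$. Indeed, a supersingular curve has a model over $\mathbb F_{p^2}$ with Frobenius $-p\equiv-1\bmod N$, and $(E,-\alpha)\cong(E,\alpha)$.

Consider CM points $x$ with $p$ not split in $k$ and $p\nmid f$. For these, $k\not\subset K$. Say that $x$ *fills at $v$* if its conjugates over $Kk$ reduce onto all the supersingular points of $X$.

**4.2. Lemma.**

1. *For fixed $p$ and $v$, all but finitely many such $x$ fill at $v$.*
2. *Suppose that $p$ is sufficiently large, and that $f$ is divisible by three primes in $[p/2,p)$ that split completely in $K$. Then $x$ fills at $v$.*

**Proof.** (1) Let $B$ be the quaternion algebra ramified at $p$ and $\infty$, with a maximal order $\mathcal O_B$. Hats denote finite adeles.

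The supersingular points of level $N$ form a set $B^\times\backslash\widehat B^\times/U$. The Weil pairing is given by the reduced norm in $\mathbb Q_{>0}\backslash\widehat{\mathbb Q}^\times/{\rm Nrd}\,U$. Reduction of $x$ gives an embedding $k\subset B$ and an element $\beta\in\widehat B^\times$ with $k\cap\beta\widehat{\mathcal O}_B\beta^{-1}={\rm End}(E)$. By (4.1), the classes of $\xi\beta$, for $\xi\in\widehat k^\times$, are the reductions of the points $[\xi^{\pm1}]x$ (compare [2]).

We use Duke's theorem [4] in the adelic form of [7, Theorem 4.6]. It says that, as $|D|\to\infty$, every weak limit of the Haar probability measures on these torus orbits in $PB^\times(\mathbb Q)\backslash PB^\times(\mathbb A)$ is a probability measure invariant under the adelic norm one group.

Choose an open subgroup $U'\subset U$ such that ${\rm Nrd}\,U'$ acts trivially on $K\cap\mathbb Q^{\rm ab}$. A supersingular point $s$ of $X$ has a representative $\beta'$ with ${\rm Nrd}\,\beta'\in\mathbb Q_{>0}{\rm Nrd}\,\beta$. Consider the map of finite sets
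$$B^\times\backslash\widehat B^\times/\widehat{\mathbb Q}^\times U'\longrightarrow
C=\mathbb Q_{>0}\backslash\widehat{\mathbb Q}^\times/\widehat{\mathbb Q}^{\times2}{\rm Nrd}\,U'.$$

Suppose that the torus orbit misses the class of $\beta'$ along an infinite sequence of points $x$. We may assume that the classes of $\beta$ and $\beta'$ are constant. Each orbit gives mass at least $1/|C|$ to the fibre containing these two classes, and so does any weak limit. Invariance under the norm one group then gives every point of that fibre positive mass. This is a contradiction.

So for large $|D|$ there is $\xi$ with $\xi\beta\in B^\times\beta'\widehat{\mathbb Q}^\times U'$. Absorbing the scalar into $\xi$, we get $\xi\beta\in B^\times\beta'U'$. Taking norms shows that $[\xi]$ is induced by an element of ${\rm Gal}(\overline{\mathbb Q}/Kk)$. So $s$ is the reduction of a conjugate of $x$ over $Kk$.

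(2) Let the three primes be $q_1,q_2,q_3$. Write $x$ as the quotient of a point $x'=(E',\alpha')$ of conductor $f/(q_1q_2q_3)$ by subgroups $C_i$ of order $q_i$. Let $e_i\le2$ be the number of subgroups of order $q_i$ stable under ${\rm End}(E')$.

The units of ${\rm End}(E')\otimes\mathbb Z_{q_i}$ fix $x'$ and permute the other $q_i+1-e_i$ subgroups transitively. Their norms act trivially on $K\cap\mathbb Q^{\rm ab}$. So every quotient of $x'$ by three non-stable subgroups is conjugate to $x$ over $Kk$.

Let $n_p\ll p$ be the number of supersingular points of $X$. By Jacquet–Langlands and the Eichler–Shimura–Weil bound, $T_{q_i}$ has norm at most $2\sqrt{q_i}$ on functions on these points with sum zero. Inclusion–exclusion over the stable subgroups shows that the number of our quotients reducing to a given point is
$$\frac1{n_p}\prod_{i=1}^3(q_i+1-e_i)+O(p^{3/2}).$$
The main term is $\gg p^2$, so this is positive for large $p$. ∎

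## 5. Split primes

Let $Y$ and $G$ be as in 2.2. Fix a proper subgroup $H\subset G$, and put $Y'=Y/H$ and $n=[G:H]\ge2$. Call a CM point $x$ *exceptional* if some point of $Y'$ above $x$ is defined over $(Kk)^{\rm ab}$.

If transitivity fails in 2.2 at an unramified point $x$, then $x$ is exceptional for some $H$. So it suffices to show, for each $H$, that there are only finitely many exceptional points.

Choose a function $t$ with $K(Y')=K(j,t)$ that is integral over $\mathcal O_K[j]$. Let $R$ be its minimal polynomial and $\delta$ the discriminant of $R$. Since $Y$ has no congruence part, $t\notin\mathcal F$.

**5.1. Proposition.** *There is a constant $c$ with the following property. Suppose that $|D|>c$, and that two distinct primes $\ell_1,\ell_2\in(c,(\log|D|)^2]$ split completely in $Kk$ and do not divide $D$. Then $x$ is not exceptional.*

**Proof.** Suppose that $y\in Y'((Kk)^{\rm ab})$ lies above $x=(E,\alpha)$. For large $|D|$ we have $\delta(j(x))\ne0$. So
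$$\Omega=Kk(y)=Kk(j(x),t(y)),$$
and $\Omega/Kk$ is abelian.

Fix $\eta>0$ with $4\eta\log_2n<1/4$. Let $M$ be minimal with
$$r:=2^{(M+1)^2}\ge|D|^{4\eta},$$
and put $\kappa=\lfloor|D|^{2\eta}\rfloor$. Then $M\ll\sqrt{\log|D|}$ and $r=|D|^{4\eta+o(1)}$. Any quantity $\exp O(M\log\ell_1\ell_2)$ is $|D|^{o(1)}$.

*Step 1: Frobenius.* Put $\ell=\ell_1$, and choose primes $\mathfrak l_1,\mathfrak l_2$ of $Kk$ above $\ell_1,\ell_2$. Embed $Kk$ in $\mathbb Q_\ell$ by $\mathfrak l_1$. As $\ell>c$, we may assume $\delta\not\equiv0\bmod\ell$. Let $\varphi_2\in{\rm Gal}(\Omega/Kk)$ extend the Frobenius of $Kk(x)$ at $\mathfrak l_2$.

Call a $Kk$-embedding $\iota:\Omega\to\overline{\mathbb Q}_\ell$ *good* if $\Delta(\iota j(\varphi_2^bx))$ is a unit for $0\le b\le M$. The conjugates of $j(x)$ have distinct reductions. By (4.3), the proportion of embeddings that are not good is
$$\ll(M+1)\deg\Delta\cdot|D|^{-1/3},$$
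which is less than $1/2$.

At a good embedding, $\iota j(x)$ is unramified and $\iota t(y)$ is a simple root of $R(\iota j(x),T)$ modulo $\ell$. Hence $\Omega/Kk$ is unramified at $\mathfrak l_1$. Let $\varphi_1$ be its Frobenius there. Since the extension is abelian, this one element serves for every $\iota$.

*Step 2: a point on the fibre product.* Put $W=W(Y',(\ell_1\ell_2)^M)$. For $0\le a,b\le M$, let $j_{ab}$ and $t_{ab}$ be the functions $j$ and $t$ on the factor with $d=\ell_1^a\ell_2^b$.

By (4.2), the points $\varphi_1^a\varphi_2^by$, together with the subgroup $E[\mathfrak p_1^M\mathfrak p_2^M]$, define a point $w\in W$.

By 2.4, $W$ is geometrically irreducible, and the $r$ monomials
$$\mu=\prod_{a,b}t_{ab}^{e_{ab}},\qquad e_{ab}\in\{0,1\},$$
are linearly independent functions on it.

*Step 3: the auxiliary function.* Put $u_{ab}=1/\Delta(j_{ab})$ and $z_{ab}=(j_{ab},t_{ab},u_{ab})$. For good $\iota$, Lemma 4.1 gives
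$$\iota z_{ab}(w)=\Psi^a(\iota z_{0b}(w)).$$
So, modulo $\ell^\kappa$, the value $\iota\mu(w)$ is given by a polynomial over $\mathbb Z_\ell$ in the $\iota z_{0b}(w)$. This polynomial is independent of $\iota$ and has degree at most
$$d_0=c_\ell^M(\kappa+(M+1)^2)=\kappa|D|^{o(1)}.$$

The coordinates of the $z_{0b}$ are functions on the smaller curve $W_0=W(Y',\ell_2^M)$. On it each has degree $O(\ell^2\ell_2^Mn^{M+1})=|D|^{o(1)}$.

Let $\mathcal M\subset\mathbb Q_\ell(W_0)$ be the $\mathbb Z_\ell$-module generated by the monomials of degree at most $d_0$ in these functions. Its elements have a common polar divisor of degree $\kappa|D|^{o(1)}$. So $\mathcal M$ is free of rank at most $\kappa|D|^{o(1)}$, and
$$|\mathcal M/\ell^\kappa\mathcal M|\le\exp(|D|^{4\eta+o(1)}).$$

Each monomial $\mu$ has been assigned an element $\bar\mu\in\mathcal M$. There are at least $\exp(|D|^{5\eta})$ integer vectors $(c_\mu)$ with $0\le c_\mu\le\exp(|D|^\eta)$. By the pigeonhole principle there are integers $c_\mu$, not all zero, with
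$$|c_\mu|\le\exp(|D|^\eta),\qquad \sum c_\mu\bar\mu\in\ell^\kappa\mathcal M.$$
The function $F=\sum c_\mu\mu$ is non-zero on $W$, and $\iota F(w)\equiv0\bmod\ell^\kappa$ for every good $\iota$.

*Step 4: the product formula.* The number $F(w)\in\Omega$ is an algebraic integer. If it is non-zero, taking its norm gives
$$h(F(w))\ge\frac{\kappa\log\ell}{2[Kk:\mathbb Q]}\gg|D|^{2\eta}.$$
On the other hand, each $t_{ab}(w)$ is a conjugate of $t(y)$, and $h(t(y))\ll1+h(j(x))$. So (4.3) gives
$$h(F(w))\le\log r+|D|^\eta+(M+1)^2h(t(y))\le|D|^{\eta+o(1)}.$$
Hence $F(w)=0$.

*Step 5: counting zeros.* The function $F$ is defined over $K$. It therefore vanishes at all conjugates of $w$ over $Kk$, and there are $\gg|D|^{1/3}$ of them. But its degree on $W$ is at most
$$\sum_{a,b}\deg t_{ab}\ll(M+1)^2(\ell_1\ell_2)^Mn^{(M+1)^2}=|D|^{4\eta\log_2n+o(1)}\le|D|^{1/4}.$$
This is a contradiction. ∎

## 6. Supersingular primes

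We keep the notation of §5, and spread $Y'\to X$ out over a localisation of $\mathcal O_K$.

**6.1. Proposition.** *There is a set $\mathcal P$ of primes of positive natural density, all splitting completely in $K$, with the following property. For each $p\in\mathcal P$ there are a place $v$ above $p$ and supersingular points $s_0,s_1$ of $X$ modulo $v$ such that:*

1. *the map $Y'\to X$ is finite étale above $s_0$ and $s_1$;*
2. *every point above $s_0$ is rational over $\mathbb F_{p^2}$;*
3. *no point above $s_1$ is rational over $\mathbb F_{p^2}$.*

**Proof.** Choose an imaginary quadratic field $k_0\not\subset K$, a prime $q$ splitting completely in $Kk_0$, and an odd integer $M$ with $2^{(M+1)/2}>|G|^2$.

By 2.4, the pull-back of $W(Y,q^M)$ to $X_{Nq^M}$ is a Galois cover with group $G^{M+1}$ and no congruence part. Apply 5.1 to it over $K(\zeta_{Nq^M})$, for every proper subgroup. Use two fixed split primes, and CM points with field $k_0$ whose conductor is a large prime. For these points the conclusion of 2.2 holds.

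Put $\mathcal K=(Kk_0)^{\rm ab}$, and let $\varphi\in{\rm Gal}(\overline{\mathbb Q}/Kk_0)$ be a Frobenius element above $q$. By (4.2), we obtain a CM point $x_0\in X$ with the following property. The points $x_i=\varphi^ix_0$, $0\le i\le M$, are not branch points, and the fields
$$L_i=\mathcal K(\pi^{-1}(x_i))$$
are linearly disjoint over $\mathcal K$, each with group $G$.

Put $A=L_0L_1$, and choose $\theta_0\in{\rm Gal}(\overline{\mathbb Q}/K)$ non-trivial on $k_0$. The fields $\theta_0\varphi^{2i}(A)$, for $0\le i<(M+1)/2$, are linearly disjoint over $\mathcal K$. If each met $A$ non-trivially, we would have $[A:\mathcal K]\ge2^{(M+1)/2}>|G|^2$. So some $\theta=\theta_0\varphi^{2i}$ satisfies
$$\theta(A)\cap A=\mathcal K.$$

The element $\theta^2$ fixes $x_0$ and $x_1$. To see this, take a large prime with Frobenius $\theta$ in a Galois number field containing $Kk_0(x_0,x_1)$. It splits completely in $K$ and is inert in $k_0$. Both points therefore reduce to supersingular points, which are rational over $\mathbb F_{p^2}$. Thus $\theta^2x_i$ and $x_i$ agree modulo infinitely many primes, and so are equal.

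Now let $\tau\in{\rm Gal}(\overline{\mathbb Q}/\theta(A))$. Its action on $A$ can be any element of ${\rm Gal}(A/\mathcal K)$. We have
$$(\theta\tau)^2=\theta^2(\theta^{-1}\tau\theta)\tau,$$
and $\theta^{-1}\tau\theta$ fixes $A$. So $(\theta\tau)^2$ acts as $\theta^2\tau$ on the two torsors $\pi^{-1}(x_0)$ and $\pi^{-1}(x_1)$. It can therefore be made to induce any pair of $G$-equivariant permutations of them.

A transitive permutation group of degree at least two contains an element without fixed points. So we may choose $\tau$ such that $(\theta\tau)^2$ fixes every point of $Y'$ above $x_0$ and no point of $Y'$ above $x_1$.

Take a Galois number field containing $Kk_0$ over which all these points are defined. Let $\mathcal P$ consist of the primes having a place $v$ with Frobenius $\theta\tau$ in that field. Let $s_i$ be the reduction of $x_i$ at $v$. After discarding finitely many primes, (1)–(3) hold. Chebotarev's theorem gives the density. ∎

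**6.2. Lemma.** *Suppose that $p\in\mathcal P$ does not split in $k$, that $p\nmid f$, and that $x$ fills at the place $v$ of 6.1. Then $x$ is not exceptional.*

**Proof.** The completion of $Kk$ at $v$ is the quadratic field $k_p$. Let $\varphi\in{\rm Gal}((Kk)^{\rm ab}/Kk)$ be the image of $p\in k_p^\times$ under local reciprocity at $v$. Whether $p$ is inert or ramified, $\varphi$ acts on the residue field as the $p^2$-power map.

Modulo $k^\times$, the corresponding idele of $k$ is an element of $\widehat{\mathbb Z}^\times$ congruent to $1$ mod $N$. So, by (4.1), $\varphi$ fixes $x$ and its conjugates over $Kk$.

Suppose that $y\in Y'((Kk)^{\rm ab})$ lies above $x$. Choose $\tau_0,\tau_1\in{\rm Gal}((Kk)^{\rm ab}/Kk)$ such that $\tau_ix$ reduces to $s_i$.

The points $\varphi\tau_0y$ and $\tau_0y$ lie above $\tau_0x$, and they have the same reduction by 6.1(2). They are equal by 6.1(1). Since the group is abelian, $\varphi$ also fixes $\tau_1y$. The reduction of $\tau_1y$ is then an $\mathbb F_{p^2}$-point above $s_1$, contradicting 6.1(3). ∎

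## 7. Proof of Theorem 2.2 and the corollaries

**7.1. Proof of Theorem 2.2.** Suppose that, for some $H$, there is an infinite sequence of exceptional points. Then $|D|\to\infty$ along it. Remove from $\mathcal P$ the primes not exceeding the constant $c$ of 5.1.

For each point, let $p_1<p_2$ be the two least primes of $\mathcal P$ not dividing $f$. All but one of the primes of $\mathcal P$ below $p_2$ divide $f$. Since $\mathcal P$ has positive density,
$$p_2\ll\log(2f)\ll\log|D|.$$
By 5.1, for large $|D|$ the primes $p_1$ and $p_2$ cannot both split in $k$. Let $p$ be one that does not.

If $p$ is constant along a subsequence, then all but finitely many points of that subsequence fill at $v$, by 4.2(1).

Otherwise $p\to\infty$. Then $\mathcal P$ eventually has at least four primes in $[p/2,p)$, and all but at most one of them divide $f$. So $x$ fills at $v$, by 4.2(2).

Both cases contradict 6.2. This proves Theorem 2.2, and with it Theorems 1.2 and 1.3. ∎

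**7.2. Proof of Corollary 1.4.** Above finite values of $j$, a congruence cover of the $j$-line ramifies only at $0$ and $1728$, with indices dividing $3$ and $2$ respectively. So $T^n-(j-a)$ has no root in $\mathcal F$, and 1.2 applies. ∎

**7.3. Proof of Corollary 1.5.** Each geometric component $Y$ of the curve
$$\{(x,P)\in X_0(N)\times A:\phi(x)=pP\}$$
is étale over $X_0(N)$, of degree a power of $p$. The degree is not $1$, since otherwise $p^2$ would divide $\deg\phi$.

If the corollary fails, Theorem 1.2 shows that some component $Y$ is a congruence curve. Being étale over the complete curve $X_0(N)$, it has cusp widths dividing $N$. By Wohlfahrt's theorem [18], the level of a congruence curve is the least common multiple of its cusp widths. So $X(N)$ dominates $Y$, and $p$ divides $|{\rm SL}_2(\mathbb Z/N)|$. This contradicts the hypothesis. ∎

## 8. Further problems

We do not settle the following two extensions.

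**8.1. Problem.** Let $Y\to X^n$ be a Galois cover with no congruence part. Prove that the special points whose fibre is reducible over $(Kk_1\cdots k_n)^{\rm ab}$ lie in finitely many proper special subvarieties.

The argument of §6 would need a joint form of 4.2 for several coordinates.

**8.2. Problem.** Let $E/K$ be an elliptic curve without complex multiplication, and let $P(j,T)$ be irreducible over $\mathcal F$. Prove that $P(j(E'),T)$ is irreducible over $K(E_{\rm tors})$ for all but finitely many $E'$ isogenous to $E$.

For isogenies of large prime degree, distinct conjugates of $E'$ are not linked by small isogenies, so §5 does not apply.
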